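\documentclass[11pt]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}

\title[Lattice trees, lattice animals and the CRT]{Lattice trees, lattice animals and the continuum random tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

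\begin{document}

\begin{abstract}
We study lattice trees and lattice animals with exactly $n$ bonds in $\Z^d$. We show that the square condition alone implies that their number is asymptotic to a constant times $n^{-5/2}\lambda^n$, and that a uniformly chosen one converges, with distances rescaled by $n^{-1/2}$, to the Brownian continuum random tree in the Gromov-Hausdorff-weak topology.

If $d>8$ and the critical two-point function is asymptotic to a multiple of $|x|^{2-d}$, then the embedding, rescaled by $n^{-1/4}$, converges uniformly to Brownian motion indexed by this tree. Both hypotheses are known for sufficiently spread-out models in every dimension $d>8$, and for the nearest-neighbor model in high dimensions. In these cases we obtain the predicted counting exponent of lattice animals and their convergence to integrated super-Brownian excursion.

As an application, we determine the scaling limit of simple random walk on a uniform lattice tree or lattice animal.
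\end{abstract}

\maketitle

\begin{quote}
{\tiny \tableofcontents }
\end{quote}

\section{Introduction}
\label{S:intro}
This paper identifies the scaling limit, as metric measure spaces, of high-dimensional \emph{lattice trees} and \emph{lattice animals} with a prescribed number of bonds. The limit is the Brownian continuum random tree (CRT).\smallskip

\noindent{\bf Sampling and the lower mass-bound. }
Athreya, L\"ohr and Winter \cite{ALW16} split Gromov-Hausdorff-weak convergence into two tasks. One is convergence of the distances between finitely many sampled points, that is, Gromov-weak convergence. The other is a uniform lower bound on the mass of balls. Their motivation was the invariance principle of \cite{ALW17}, by which random walks on trees converge in path space once the trees converge Gromov-Hausdorff-weakly. The criterion is meant for models that are not coded by a tractable excursion. It has been applied, for instance, to uniform spanning trees \cite{ANS24}, where Wilson's algorithm takes the place of such a coding.\smallskip

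\noindent{\bf Branched polymers. }
A lattice animal is a finite connected subgraph of the lattice, and a lattice tree is an animal without cycles. These are the standard models of branched polymers. All their parts interact through self-avoidance, and no coding by independent variables is known. Let $a_n$ count the trees, or the animals, with $n$ bonds up to translation. It has been expected since \cite{LI79} that for $d>8$,
\begin{equation}\label{e:conj}
 a_n\sim C_*\,n^{-5/2}\lambda^n .
\end{equation}
Aldous \cite{Ald93b} proposed that a large branched polymer then looks like a CRT embedded in $\R^d$ by Brownian motion. The resulting random measure on $\R^d$ is called \emph{integrated super-Brownian excursion} (ISE).\smallskip

\noindent{\bf What was known. }
The \emph{square condition} was introduced in \cite{BFG86,TH87} as a criterion for mean-field behavior of the susceptibility. Hara and Slade \cite{HS90} verified it in high dimensions by the lace expansion, for trees and for animals. The asymptotics of the critical two-point function were found in \cite{HHS03,Har08}. All these results concern generating functions.

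For \emph{trees}, finer lace expansions gave \eqref{e:conj} in \cite{HS92} and convergence of the mass distribution to ISE in \cite{DS98}. Much is also known about critical spread-out trees conditioned on their height instead of their size: moment measures \cite{Hol08}, survival probability \cite{HH13}, range \cite{HP20}, historical process \cite{CFHP23}, and the limit of the random walk \cite{BCF25}. For critical percolation, a full scaling limit was recently obtained in \cite{BH26}.\smallskip

\noindent{\bf Results. }
Let $A_n$ be a uniform lattice tree, or a uniform lattice animal, with $n$ bonds. We prove the following.
\begin{enumerate}
\item The square condition implies \eqref{e:conj} (Theorem~\ref{T:count}).
\item The square condition implies that $A_n$, with graph distance or effective resistance divided by a multiple of $\sqrt n$, converges Gromov-Hausdorff-weakly to the CRT (Theorem~\ref{T:crt}).
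\item Under the two-point asymptotics, the embedding divided by a multiple of $n^{1/4}$ converges jointly and uniformly (Theorem~\ref{T:space}). In particular, the mass distribution converges to ISE, and the vertex set converges to its support.
\end{enumerate}
All three statements hold unconditionally for sufficiently spread-out models in every dimension $d>8$, and for the nearest-neighbor model when $d$ is large. To our knowledge, none of them was known for animals in any dimension. For trees, the new points are the metric and uniform convergence at fixed size, and the fact that no expansion or small parameter is needed beyond the hypotheses.\smallskip

\noindent{\bf Method. }
A polymer with two marked vertices is a chain of ``ribs'' joined by bridges. Under the square condition, two long chains that are linked end to end interact only near the link. The possible limit laws of the two ends of a long chain therefore form a group under concatenation. We show that this group is trivial and that its only element is a product measure. Additive functionals of long chains then behave like sums of independent variables.

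Weak limits of this kind say nothing about one fixed size $n$. To get there, we use that self-avoidance bounds the size distribution of a chain \emph{pointwise} by the convolution of the size distributions of its halves. This turns a qualitative decay of characteristic functions into a sharp $\ell^2$ bound, and so into a local limit theorem.

Several ingredients are borrowed. The diagram bounds are those of \cite{HS90}. Differential inequalities from the square condition go back to \cite{BFG86,TH87}, and their combination with submultiplicativity follows \cite{Hut19}. The use of an idempotent limit is modeled on the classical theory of compact operator semigroups. The one-arm recursion is a variant of those in \cite{KN09,HH13}. Deducing a scaling limit from two-point information is in the spirit of \cite{BH26}.

\subsection*{Outline}
Section~\ref{S:model} defines the models, the hypotheses and the limit. Section~\ref{S:chains} introduces chains and bounds their total weight. In Section~\ref{S:decouple} we show that the ends of a long chain decouple, and in Section~\ref{S:additive} we find the limits of its length, size and displacement. Section~\ref{S:fixed} contains the local limit theorem, the enumeration and Gromov-weak convergence. In Section~\ref{S:mass} we verify the lower mass-bound property. Section~\ref{S:space} treats the embedding and the random walk.

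\section{Polymers and the square condition}
\label{S:model}
In this section we fix the setting and collect three diagram bounds. We write $m[f]$ for the integral of $f$ with respect to a measure $m$, and we use words such as ``independent'' and ``tight'' also for finite measures and their products. The constants $c,C\in(0,\infty)$ may change from line to line.

Fix $d\ge2$ and a finite set $\Omega=-\Omega\subseteq\Z^d\setminus\{0\}$ containing the unit vectors. Put $L:=\max_{e\in\Omega}|e|$. A \emph{bond} is a pair $\{x,y\}$ with $y-x\in\Omega$.

\begin{definition}[polymers]
An \emph{animal} is a finite, non-empty, connected graph $A$ with vertex set $V(A)\subseteq\Z^d$ whose edges are bonds. A \emph{tree} is an animal without cycles. We fix one of the two classes and call its members \emph{polymers}. The \emph{size} $|A|$ is the number of bonds.
\end{definition}

Let $a_n$ be the number of translation classes of polymers of size $n$, and let $A_n$ be uniform among them. The limit $\lambda:=\lim a_n^{1/n}\in[1,\infty)$ exists \cite{Kla67,Kle81}. Put $z:=1/\lambda$ and $b:=z\,\#\Omega$. Let $W$ be the measure that gives mass $z^{|A|}$ to each polymer containing $0$. The critical two-point function is $G(x):=W(x\in V(A))$.

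\begin{definition}[hypotheses]
The \emph{square condition} is
\begin{equation}\tag{S}
 G^{*4}(0)=\sum\nolimits_x (G*G)(x)^2<\infty .
\end{equation}
The \emph{two-point asymptotics} hold if
\begin{equation}\tag{G}
 d>8\quad\text{and}\quad G(x)\sim c_G|x|^{2-d}\ \text{ as }|x|\to\infty,
\end{equation}
for some $c_G\in(0,\infty)$, and $G(0)<\infty$.
\end{definition}

Under (G) we have $G*G(x)\le C(1+|x|)^{4-d}$, so (G) implies (S). \emph{We assume \textup{(S)} throughout}, and we say so whenever (G) is used.

\begin{example}[known cases]\label{Ex:known}
Both (S) and (G) hold, for trees and for animals, if $d>8$ and $\Omega=\{0<\|x\|_\infty\le L_0\}$ with $L_0$ large \cite{HS90,HHS03}. They also hold for nearest-neighbor bonds if $d$ is large \cite{HS90,Har08}. For nearest-neighbor bonds, the infrared bound of \cite{FH21} gives (S) for all $d\ge18$.
\hfill$\qed$
\end{example}

A \emph{bridge} of $A$ is a bond whose removal disconnects $A$. The components left after removing all bridges are the \emph{blobs}. Two distinct vertices lie in the same blob if and only if they are joined by two bond-disjoint paths. The blobs and bridges form the \emph{bridge tree}. For a tree, all blobs are single vertices. We write $\#B$ for the number of vertices of a blob $B$. Under $W$, the letter $B$ denotes the blob of $0$.

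For $x,y\in V(A)$ consider the path between their blobs in the bridge tree. Let $\ell(x,y)$ be its number of bridges, and $\ell^+(x,y)$ the total number of vertices in its blobs. The letter $r$ stands for either the graph distance or the effective resistance on $A$, with unit resistances. In both cases
\begin{equation}\label{e:compare}
 \ell\le r\le \ell^+-1,
\end{equation}
and $r(x,y)=r(x,v)+1+r(v',y)$ if the way from $x$ to $y$ crosses a bridge from $v$ to $v'$. The measure $\mu_n$ is either the uniform distribution on $V(A_n)$ or the \emph{degree measure}, which gives mass $\deg(x)/2n$ to $x$. The root $\rho_n$ is sampled from $\mu_n$.

The CRT $(\T,r_\T,\rho,\mu)$ is the compact $\R$-tree coded by twice a standard Brownian excursion. Its measure has full support, and its root can be regarded as a sample from $\mu$. A \emph{shape} with $k\ge3$ leaves is a tree with leaves labeled $1,\dots,k$ and $k-2$ unlabeled inner vertices of degree three. By \cite{Ald93a}, the subtree spanned by $k$ independent samples from $\mu$ has a given shape and edge lengths $s_1,\dots,s_{2k-3}$ with density
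\begin{equation}\label{e:aldous}
 S\,e^{-S^2/2},\qquad S:=s_1+\dots+s_{2k-3}.
\end{equation}
Given $\T$, let $\phi\colon\T\to\R^d$ be the continuous centered Gaussian process with $\phi(\rho)=0$ such that $\phi(x)-\phi(y)$ has covariance $r_\T(x,y)I$, with independent coordinates. We normalize ISE to be $\phi_*\mu$.

\begin{lemma}[diagram bounds]\label{L:diagram} $ $
\begin{enumerate}
\item The sum of $z^{|A|}$ over all polymers containing bond-disjoint, possibly trivial, paths from $x_i$ to $y_i$, $1\le i\le k$, is at most $\prod_iG(y_i-x_i)$.
\item $\sum_xG(x)=\infty$.
\item $W[(\#B)^2]<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with the $k$ paths, and repeatedly add an unused bond of $A$ to one piece that it touches. This ends with polymers $A_i\ni x_i,y_i$ whose bond sets partition that of $A$. They determine $A$.

(2) Suppose that $\chi:=\sum_xG(x)<\infty$. For $k\ge2$, a subtree of $A$ spanning $0$ and $k$ further points splits into $2k-1$ possibly trivial paths, arranged in one of $(2k-3)!!$ shapes. By (1), $W[(\#V(A))^k]\le(2k-3)!!\,\chi^{2k-1}$. So $\#V(A)$, and hence $|A|$, has an exponential moment under $W$. This contradicts the definition of $z$.

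(3) Let $y,y'\in B$. Two bond-disjoint paths from $0$ to $y$ form a closed trail. Follow two bond-disjoint paths from $y'$ to $0$ until they first meet this trail, at $v$ and $v'$. The points $0,y,v,v'$ cut the trail into four paths. Apply (1). The sum over $y'$ gives $G*G(v-v')\le G*G(0)$, and the remaining sum is at most $6\,G^{*4}(0)$. Since $G(0)\ge1$, we have $G^{*j}(0)\le G^{*4}(0)$ for $j\le 4$.
\end{proof}

\section{Chains of ribs}
\label{S:chains}
Here we decompose polymers along bridges. We describe a surgery that joins disjoint polymers at bounded cost, and use it to show that the total weight of chains of a given length is of order one (Proposition~\ref{P:Z}).

\begin{definition}[chains and ribs]
A \emph{chain} is a translation class of triples $(A,x,y)$, where $A$ is a polymer and $x,y\in V(A)$. Its \emph{length} is $m:=\ell(x,y)+1$. Removing the bridges between $x$ and $y$ leaves chains $R_1,\dots,R_m$ of length one, called \emph{ribs}. We put $N:=|A|+1$ and $\Delta:=y-x$. There is also an \emph{empty chain}, with $m=N=0$ and $\Delta=0$.
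\end{definition}

The two endpoints of a rib $R$ lie in one blob $B(R)$, which we call the blob of the rib. For $m\ge1$ let $\nu_m$ give mass $bz^{|A|}$ to each chain of length $m$, and let $\nu_0$ be the unit mass at the empty chain. These measures are invariant under exchanging $x$ and $y$. Let $Z_m$ be the total mass of $\nu_m$. By Lemma~\ref{L:diagram},
\begin{equation}\label{e:nu1}
 Z_1\le\nu_1[\#B]=b\,W[(\#B)^2]<\infty .
\end{equation}

To \emph{concatenate} two non-empty chains, choose $e$ uniformly in $\Omega$, start the second chain at offset $e$ from the endpoint of the first, and add the bond between them. Concatenation with the empty chain has no effect. Then
\begin{equation}\label{e:concat}
 \nu_{m+m'}=\text{concatenation of $\nu_m\otimes\nu_{m'}$, restricted to vertex-disjoint pairs.}
\end{equation}
The quantity $N$ is additive under concatenation, and $\Delta$ is additive up to the vector $e$. Dropping the restriction in \eqref{e:concat} gives an upper bound, and we call this \emph{cutting}. For example, $Z_{m+m'}\le Z_mZ_{m'}$.

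Let chains start at $0$, and put $g_i(v):=\nu_i(v\in R_i)$ and $g:=\sum_{i\ge1}g_i$. Cutting gives
\begin{equation}\label{e:visit}
 \nu_m(v\in R_i)\le g_i(v)\,Z_{m-i}.
\end{equation}

\begin{lemma}[square summability]\label{L:g}
We have $g\in\ell^2(\Z^d)$. Consequently $g\star g(x):=\sum_vg(v)g(v+x)$ tends to $0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
A rib from $0$ to $y$ that contains $v$ has two bond-disjoint paths from $0$ to $y$, and a path from $v$ that first meets them at some vertex $w$. Hence $g_1\le b\,f*G$, where $f(w):=G(w)\,G*G(w)$ has sum $G^{*3}(0)<\infty$. Cutting before the last rib gives $g\le g_1+z\,G*1_\Omega*g_1$. Both $G$ and $G*G$ belong to $\ell^2$, so the claim follows from Young's inequality.
\end{proof}

For the surgery, fix $k\in\{2,3\}$, distinct points $o_1=0,o_2,\dots,o_k$, an animal $\Gamma$ containing them, and $J\in\N$.

\begin{definition}[good tuples and their join]
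Consider $k$ non-empty chains, the $i$-th running from $o_i$ to some point $y_i$. They are \emph{good} if they are pairwise vertex-disjoint and, in the $i$-th chain, $\ell^+(o_i,v)\le J$ for every vertex $v$ shared with $\Gamma$.

Take the union of a good tuple with the vertex set of $\Gamma$. Go through the bonds of $\Gamma$ in a fixed order, and add each one that connects two different components. The resulting polymer, marked at $y_1,\dots,y_k$ and taken up to translation, is the \emph{join}.
\end{definition}

\begin{lemma}[surgery]\label{L:surgery}
The following hold, with $C$ depending on $\Gamma$ and $J$.
\begin{enumerate}
\item For $k=3$, each marked polymer is the join of at most $C$ good triples.
\item For $k=2$ and chains of lengths $m_1,m_2$, the join is a chain whose length is within $C$ of $m_1+m_2$. The first $m_i-C$ ribs seen from $y_i$ are unchanged. Given the join and $m_1$, there are at most $C$ possible good pairs.
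\item One can choose $(o_i)$, $\Gamma$ and $J$ such that the following is true for all $\zeta\in(0,1]$ and $\eps\ge0$. If the measure $\sum_{m\ge0}\zeta^me^{-\eps N}\nu_m$ has total mass $\Phi\in[2,\infty)$, then its $k$-fold product gives mass at least $\Phi^k/16$ to the good tuples.
\end{enumerate}
\end{lemma}

\begin{proof}
The added bonds are bridges. In particular, a join of trees is a tree. Let $Y$ consist of the blobs that meet $\Gamma$, and of the blobs of the $i$-th chain that lie between $o_i$ and a vertex of $\Gamma$, for $i\le k$. Then $Y$ is a subtree of the bridge tree of the join. Its blobs have at most $C$ vertices in total, including all $o_i$. Moreover, $Y$ meets the path between $y_i$ and $y_j$ whenever $i\ne j$.

Suppose that, besides the join, we know one blob of $Y$. Then there are at most $C$ choices for the position of the origin and for the set of added bonds. These choices determine the tuple.

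(1) The three paths between the $y_i$ all meet $Y$, so their common blob lies in $Y$.

(2) The distance from $y_i$ to $Y$ in the bridge tree is within $C$ of $m_i$. This gives the length of the join, and it locates a blob of $Y$ up to $C$ choices. A rib whose blob is not in $Y$ contains no vertex of $\Gamma$, so the ribs before $Y$ are unchanged.

(3) Tuples of non-empty chains have mass $(\Phi-1)^k\ge\Phi^k/8$. By cutting, the event that chains $i$ and $j$ intersect has mass at most $\Phi^k\,g\star g(o_i-o_j)$. By Lemma~\ref{L:g} we can choose the $o_i$ so that these masses sum to at most $\Phi^k/32$. Then fix $\Gamma$. The event that a given chain, translated to start at $0$, contains $v$ with $\ell^+(0,v)>J$ has mass at most
\[
 \Phi^k\sum\nolimits_j\nu_j\bigl(v\in R_j,\ \ell^+(0,v)>J\bigr).
\]
The sum tends to $0$ as $J\to\infty$, because $g(v)<\infty$. Only finitely many $v$ matter, so for large $J$ these events also have total mass at most $\Phi^k/32$.
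\end{proof}

\begin{proposition}[bounded weights]\label{P:Z}
For all $m$ we have $1\le Z_m\le C$.
\end{proposition}

\begin{proof}
We have $\sum_mZ_m=1+b\sum_xG(x)=\infty$, so submultiplicativity gives $Z_m\ge1$. Let $\zeta_*:=1/\lim Z_m^{1/m}\in(0,1]$ and $\tilde Z_m:=\zeta_*^mZ_m\ge1$. On $[\zeta_*/2,\zeta_*)$ the function $\Phi(\zeta):=\sum_mZ_m\zeta^m$ is finite and at least $2$, and it diverges at $\zeta_*$.

Joining changes size and length by a bounded amount, and a chain of length $m$ is the join of at most $Cm$ good pairs. So Lemma~\ref{L:surgery} gives $\Phi^2\le C\Phi'$ on this interval. Integration yields $\Phi(\zeta)\le C/(\zeta_*-\zeta)$. Taking $\zeta=(1-1/m)\zeta_*$, we get $\sum_{j\le m}\tilde Z_j\le Cm$. Now average the inequality $2\tilde Z_m^{1/2}\le\tilde Z_j+\tilde Z_{m-j}$ over $j\le m$ to obtain $\tilde Z_m\le C$.

It remains to show $\zeta_*=1$. Since $|\Delta|\le L\sum_i\#B(R_i)$, cutting and \eqref{e:nu1} give $\zeta_*^m\nu_m[|\Delta|]\le Cm$. By Markov's inequality, for a large constant $C'$,
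\[
 \tfrac12\le\zeta_*^m\,\nu_m(|\Delta|\le C'm)\le\zeta_*^m\,b\,G(0)\,(2C'm+1)^d .
\]
This rules out $\zeta_*<1$.
\end{proof}

\section{Decoupling the ends of a chain}
\label{S:decouple}
The aim of this section is to show that the two ends of a long chain converge and become independent (Proposition~\ref{P:decouple}). To avoid questions of periodicity we randomize the length. Put
\begin{equation}
 p_t(m):=e^{-t}t^m/m!,\qquad Q_t:=\sum\nolimits_mp_t(m)\,\nu_m .
\end{equation}
Then $1\le Q_t[1]\le C$ and $\int_0^\infty Q_t\,\dd t=\sum_m\nu_m$. The identity \eqref{e:concat} holds for $Q_{t+t'}$ and $Q_t\otimes Q_{t'}$. By \eqref{e:visit},
\begin{equation}\label{e:visitQ}
 Q_t(v\in R_i)\le Cg_i(v).
\end{equation}

\begin{definition}[assemblies]
A \emph{node} is a polymer with two or three marked vertices in one blob, up to translation. An \emph{assembly} consists of finitely many independent \emph{pieces}. Each piece is a chain sampled from some $Q_t$, or a node sampled from a fixed finite measure.

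The pieces are linked in the pattern of a fixed tree. A link attaches an endpoint of a chain, by an independent uniform bond, to an endpoint of another chain or to a marked vertex of a node. Each endpoint of a chain is used at most once, and unused ones are called \emph{free}. A \emph{junction} is a link between two chains, or a node together with its links.

The assembly is \emph{disjoint} if its pieces are pairwise vertex-disjoint. An intersection of two pieces is \emph{$J$-local} if they share a junction, and only the node and the first $J$ ribs seen from that junction are involved.
\end{definition}

\begin{lemma}[interactions are local]\label{L:local}
Let the parameters $t$ of all chains in an assembly tend to infinity. For any two pieces, the limes superior of the mass of the event that they have an intersection which is not $J$-local tends to $0$ as $J\to\infty$.
\end{lemma}

\begin{proof}
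Empty chains have vanishing mass. Up to an arbitrarily small mass, we may restrict the nodes to a finite set. View each of the two pieces from its endpoint or marked vertex facing the other piece.

If two chains share a junction, then \eqref{e:visitQ} bounds the mass in question by $C\|g\|_2\,\|\sum_{i>J}g_i\|_2$, which tends to $0$ as $J\to\infty$.

Otherwise, the offset $x$ between the two facing endpoints is independent of the two chains. Given $x$, the mass of intersection is at most $C\,g\star g(x)$. The offset is the displacement of some third chain plus an independent vector. Since $\sum_{m\ge1}\nu_m(\Delta=y)=bG(y)$ is finite and vanishes at infinity, $\sup_yQ_t(\Delta=y)\to0$. So $|x|\to\infty$ in measure, and Lemma~\ref{L:g} applies.

If one of the pieces is a node, replace its function $g$ by the indicator of a finite set.
\end{proof}

The \emph{ends} $\alpha$ and $\beta$ of a chain $(A,x,y)$ are $(A,x,y)$ and $(A,y,x)$, each translated to start at $0$. We consider weights of the form
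\begin{equation}\label{e:F}
 F_n=\exp(-\eta_nN+\ii\,\xi_n\cdot\Delta),\qquad \operatorname{Re}\eta_n\ge0,\quad \xi_n\in\R^d,\ \xi_n\to0 .
\end{equation}
Let $M^F_t$ be the image of $F\cdot Q_t$ under $(\alpha,\beta)$, and put $M_t:=M^1_t$.

We say that such measures converge if, for every $J$, their restrictions to the first $J$ ribs of both ends converge in total variation. These restrictions live on a countable set. Apart from chains shorter than $2J$, they are dominated by $C\nu_J\otimes\nu_J$. Thus, if $t_n\to\infty$, every subsequence of $M^{F_n}_{t_n}$ has a convergent subsequence, and the limit is a measure on pairs of infinite chains.

For infinite chains, let $K(\beta,\alpha)$ be the fraction of $e\in\Omega$ such that $\beta$ and $\alpha+e$ are disjoint. Define the associative product
\[
 (M\circ M')(\dd\alpha,\dd\beta'):=\iint M(\dd\alpha,\dd\beta)\,K(\beta,\alpha')\,M'(\dd\alpha',\dd\beta').
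\]
The weight $F_n$ is multiplicative under concatenation up to $O(|\xi_n|)$. By Lemma~\ref{L:local}, disjointness can be tested on finitely many ribs up to a small error. Hence, if $t_n,t_n'\to\infty$,
\begin{equation}\label{e:product}
 M^{F_n}_{t_n}\to M\ \text{ and }\ M^{F_n}_{t'_n}\to M'\quad\text{imply}\quad M^{F_n}_{t_n+t'_n}\to M\circ M'.
\end{equation}

\begin{proposition}[decoupling]\label{P:decouple}
There is a finite measure $u$ on infinite chains with $\iint K\,\dd u\,\dd u=1$ such that $M_t\to u\otimes u$ as $t\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: an idempotent. } Let $\mathcal S$ be the set of limit points of $M_t$ as $t\to\infty$. Its elements are symmetric measures with total mass in $[1,C]$. By \eqref{e:product}, $\mathcal S$ is a commutative semigroup. If $M_{t_n}\to M$ and $M_{t'_n}\to M'$, we may thin out $(t_n')$ so that $t'_n-t_n\to\infty$. Passing to a subsequence then gives $M'=M\circ M''$ with $M''\in\mathcal S$. So $\mathcal S$ is a group.

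Let $M_*$ be its identity and $\pi$ the marginal of $M_*$. Since $K\le1$, we have $M_*=M_*\circ M_*\le\pi\otimes\pi$. Let $\bM$ and $\bK$ be the integral operators on real $L^\infty(\pi)$ whose kernels are the density of $M_*$ and $K$. Then
\[
 \bM1=1,\qquad \bM\bK\bM=\bM .
\]

\emph{Step 2: irreducibility. } For $x\ne0$ fix an animal $\Gamma_x\ni0,x$. Let $K_{x,J}(\beta,\alpha)$ be the indicator that $\beta$ and $\alpha+x$ are good for $\Gamma_x$ and $J$, and let $\bK_{x,J}$ be the corresponding operator. The measure $\pi$ inherits \eqref{e:visitQ}. Hence $\beta$ and $\alpha+x$ intersect with $\pi\otimes\pi$-mass at most $C\,g\star g(x)$. It follows that for almost every $(\beta,\alpha)$ there is a pair $(x,J)$ with $K_{x,J}(\beta,\alpha)=1$. We claim that
\begin{equation}\label{e:irred}
 \bM\bK_{x,J}\bM\le C_{x,J}\,\bM\qquad\text{on non-negative functions.}
\end{equation}

Take $t_n$ with $M_{t_n}\to M_*$, and restrict $Q_{t_n}\otimes Q_{t_n}$ to good pairs. By \eqref{e:visitQ}, goodness can be tested on finitely many ribs up to a small error. So the law of the two far ends converges to the measure whose density is the kernel of $\bM\bK_{x,J}\bM$. By Lemma~\ref{L:surgery}(2), joining does not affect this limit, and the law of the join is at most
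\[
 C\sum_m\sum_{|j|\le C}p_{2t_n}(m+j)\,\nu_m .
\]
Since $Z_m\le C$ and $\sum_m|p_t(m+1)-p_t(m)|\to0$, this measure is within $o(1)$ of $C'Q_{2t_n}$ in total variation. Finally $M_{2t_n}\to M_*\circ M_*=M_*$, which proves \eqref{e:irred}.

\emph{Step 3: rank one. } The operator $\bT:=\bM\bK$ has a non-negative kernel, and it is a projection onto the range of $\bM$. Let $f\ge0$ be a non-zero element of this range. Applying \eqref{e:irred} to $\bK f$ gives $\bM\bK_{x,J}f\le C_{x,J}f$. By Step 2, a summable positive combination of the functions $\bK_{x,J}f$ is positive almost everywhere. As $\bM1=1$, so is its image under $\bM$. Hence $f>0$ almost everywhere.

Now let $f$ be any element of the range, and put $f_1:=\bT f^+$ and $f_2:=\bT f^-$. Then $f_1-f_2=f$, so $f_1\wedge f_2=f_1-f^+$ and $\bT(f_1\wedge f_2)=0$. If $f_1$ and $f_2$ were both non-zero, then $f_1\wedge f_2$ would be positive almost everywhere, and the kernel of $\bT$ would vanish. This is impossible, since $\bT1=1$. Thus $f\ge0$ or $f\le0$. The same applies to $f-a$ for every $a\in\R$, so $f$ is constant.

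Therefore $M_*=u\otimes u$ for a multiple $u$ of $\pi$, and $M_*\circ M_*=M_*$ means $\iint K\,\dd u\,\dd u=1$. Every $M\in\mathcal S$ equals $M_*\circ M\circ M_*=aM_*$ for some $a\ge0$. All powers $a^jM_*$ have mass in $[1,C]$, so $a=1$.
\end{proof}

Put $U:=u[1]$ and $\varphi_t(F):=Q_t[F]/U^2$.

\begin{cor}[factorization]\label{C:factor}
Let $F_n$ be as in \eqref{e:F} with $\eta_n\to0$, and let $t_n,t_n'\to\infty$. Then
\begin{gather}
 M^{F_n}_{t_n}-\varphi_{t_n}(F_n)\,u\otimes u\to0,\label{e:factor}\\
 \varphi_{t_n+t'_n}(F_n)-\varphi_{t_n}(F_n)\,\varphi_{t'_n}(F_n)\to0 .\label{e:mult}
\end{gather}
\end{cor}

\begin{proof}
Choose $s_n\to\infty$ so slowly that $Q_{s_n}[|F_n-1|]\to0$ and $t_n-2s_n\to\infty$. By \eqref{e:product}, every limit point of $M^{F_n}_{t_n}$ has the form $M_*\circ M\circ M_*$. It is therefore a multiple of $u\otimes u$, and comparing total masses gives \eqref{e:factor}. Then \eqref{e:mult} follows from \eqref{e:product}.
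\end{proof}

\begin{remark}[limits of assemblies]\label{R:assembly}
Consider an assembly of long chains that carry weights as in Corollary~\ref{C:factor}. Let each free endpoint carry a bounded function $f$ of finitely many ribs. By Lemma~\ref{L:local} and \eqref{e:factor}, the integral of all these weights over disjoint assemblies is, up to $o(1)$, a product. Each chain contributes $\varphi_t(F_n)$, and each free endpoint contributes $u[f]$. Each node contributes the mass of the event that it and independent samples from $u$, attached at its links, are pairwise disjoint.
\hfill$\qed$
\end{remark}

\section{Length, size and displacement}
\label{S:additive}
We now identify the limits of three additive functionals of a long chain. The size is treated through a differential equation, and the displacement through its Green function.

\begin{proposition}[length]\label{P:length}
There is $\kappa_r\in[1,\infty)$ such that, for every $\eps>0$, $Q_t(|r(x,y)-\kappa_rt|>\eps t)\to0$ as $t\to\infty$.
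\end{proposition}

\begin{proof}
We have $r(x,y)+1=\sum_if(R_i)$, where $f(R)$ is one plus the distance between the endpoints of $R$. Here $1\le f\le\#B$, so $\nu_1[f]<\infty$.

First let $f'\ge0$ be a bounded function of a rib. Since $\int_0^tp_s(j)p_{t-s}(j')\,\dd s=p_t(j+j'+1)$, the integral $Q_t[\sum_if'(R_i)]$ equals the integral over $s\in[0,t]$ of the mass of disjoint assemblies made of $Q_s$, the node measure $f'\cdot\nu_1$, and $Q_{t-s}$. By Remark~\ref{R:assembly}, it is $tU^2\kappa(f')+o(t)$, where $\kappa(f')$ is the contribution of the node. The same computation with two nodes gives $t^2U^2\kappa(f')^2+o(t^2)$ for the second moment. So $t^{-1}\sum_if'(R_i)\to\kappa(f')$ in measure.

Take $f'=f\wedge a$ and let $a\to\infty$. By cutting, the error has integral at most $C\nu_1[(f-a)^+]$. The limit $\kappa_r$ is at least $1$, because the length of the chain divided by $t$ tends to $1$.
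\end{proof}

From now on, nodes have three marked vertices and mass $z^{|A|}$. Their total mass is $W[(\#B)^2]<\infty$. Let $\Theta$ be the contribution of such a node in Remark~\ref{R:assembly}. Put $U':=u[\deg/2]$, where $\deg$ is the degree of the starting point.

A polymer with three marked vertices $x_1,x_2,x_3$ decomposes uniquely into a node around their median blob and three chains leading to the $x_i$. The $i$-th chain is empty if $x_i$ lies in that blob, and then $x_i$ is the $i$-th marked vertex of the node. Comparing weights gives the following.
\begin{equation}\label{e:tripod}
\parbox{0.85\textwidth}{The measure with mass $z^{|A|}$ on each translation class $(A,x_1,x_2,x_3)$ is the integral over $(t_1,t_2,t_3)\in\R_+^3$ of the disjoint assemblies of one node and $Q_{t_1},Q_{t_2},Q_{t_3}$.}
\end{equation}

\begin{proposition}[size]\label{P:size}
The constant $\sigma:=(b\,\Theta U')^{1/2}$ is positive, and for all $y>0$,
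\begin{equation}\label{e:stable}
 \varphi_t\bigl(e^{-yN/t^2}\bigr)\to e^{-\sigma\sqrt{2y}}\qquad\text{as }t\to\infty .
\end{equation}
Moreover, for all $t\ge0$ and $n\ge1$,
\begin{equation}\label{e:small}
 Q_t(N\le n)\le Ce^{-ct/\sqrt n},\qquad \sum\nolimits_m\nu_m(N\le n)\le C\sqrt n .
\end{equation}
\end{proposition}

\begin{proof}
Put $\Lambda(t,\eps):=Q_t[e^{-\eps N}]$ and $\chi(\eps):=\int_0^\infty\Lambda(t,\eps)\,\dd t$. By the definition of $z$, $\chi(\eps)$ is finite for $\eps>0$. Let $\tau=\tau(\eps)$ be the first $t$ with $\Lambda(t,\eps)=\frac12$. Since $Q_t[1]\ge1$, we have $\tau\to\infty$ as $\eps\to0$. Cutting gives
\begin{equation}\label{e:expdecay}
 \Lambda(t,\eps)\le C\,2^{-t/\tau}.
\end{equation}
By \eqref{e:mult}, $\Lambda(s\tau,\eps)/U^2\to(2U^2)^{-s}$ for rational $s>0$. Also by \eqref{e:mult}, the left side is asymptotically non-increasing in $s$. So with $\psi=\psi(\eps):=\log(2U^2)/\tau$,
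\begin{equation}\label{e:psi}
 \Lambda(t,\eps)\to U^2e^{-s}\qquad\text{whenever }\eps\to0\text{ and }t\psi\to s\in(0,\infty).
\end{equation}
By dominated convergence, $\chi\psi\to U^2$.

Next we differentiate. As $N=1+\sum_v\deg(v)/2$ for non-empty chains,
\[
 -\chi'(\eps)=\chi(\eps)-1+b\sum_{(A,x_1,x_2,x_3)}z^{|A|}e^{-\eps(|A|+1)}\,\frac{\deg(x_3)}2 .
\]
Apply \eqref{e:tripod} and Remark~\ref{R:assembly}, with the pointwise limit \eqref{e:psi} and the domination \eqref{e:expdecay}. This gives $-\chi'\psi^3\to b\,\Theta U^2U'=\sigma^2U^2$. On the other hand, parts (1) and (3) of Lemma~\ref{L:surgery} give $-\chi'\ge c\chi^3$ for small $\eps$. Hence $\sigma>0$, and
\[
 (\chi^{-2})'=-2\chi'/\chi^3\to2\sigma^2/U^4 .
\]
Since $\chi(0+)=\infty$, we get $\chi^{-2}\sim2\sigma^2\eps/U^4$, that is, $\psi\sim\sigma\sqrt{2\eps}$. Now \eqref{e:stable} follows from \eqref{e:psi}. The first bound in \eqref{e:small} follows from \eqref{e:expdecay} with $\eps=1/n$, and the second by integration.
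\end{proof}

\begin{proposition}[displacement]\label{P:clt}
Assume \textup{(G)}. There is $D>0$ such that under $Q_t/U^2$, as $t\to\infty$, the vector $\Delta/\sqrt t$ converges in law to a centered Gaussian with covariance $DI$. It is asymptotically independent of $N/t^2$.
\end{proposition}

\begin{proof}
Let $\gamma$ be the standard Gaussian density on $\R^d$. For $\delta=\delta(t)\to0$ put
\[
 h_t(y):=\int_\delta^{1/\delta}Q_{st}\bigl[\gamma(y-\Delta/\sqrt t)\bigr]\,\dd s .
\]
The integral over all $s>0$ equals $t^{-1}\sum_x(bG(x)+1_{x=0})\,\gamma(y-x/\sqrt t)$. By (G), it converges to $bc_G\,(\gamma*|\cdot|^{2-d})(y)$ and is bounded by $C(1+|y|)^{2-d}$. The range $s<\delta$ contributes at most $C\delta$. So does the range $s>1/\delta$, because cutting gives
\[
 \int_0^\infty s\,Q_s(\Delta=x)\,\dd s=\sum\nolimits_m(m+1)\,\nu_m(\Delta=x)\le C(1+|x|)^{4-d}.
\]
Since $d>4$, it follows that $h_t$ converges in $L^2(\R^d)$. Write $f_{s,t}(\xi):=\varphi_{st}(e^{\ii\xi\cdot\Delta/\sqrt t})$. By Plancherel's theorem there is $D>0$ with
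\begin{equation}\label{e:green}
 \int_\delta^{1/\delta}f_{s,t}(\xi)\,\dd s\to\frac2{D|\xi|^2}\qquad\text{locally in Lebesgue measure.}
\end{equation}

The function $f_{s,t}$ is real by symmetry. By \eqref{e:mult} it equals $f_{s/2,t}^2+o(1)$, so its limit points lie in $[0,1]$. Let $f_t(\xi)$ be the point of $[0,1]$ nearest to $f_{1,t}(\xi)$. As in the previous proof, \eqref{e:mult} gives $f_{s,t}(\xi)-f_t(\xi)^s\to0$ for all $s>0$ and all $\xi$. If $\delta(t)$ decreases slowly enough, we may therefore replace $f_{s,t}$ by $f_t^s$ in \eqref{e:green}. This forces $f_t(\xi)\to e^{-D|\xi|^2/2}$ locally in measure. Testing against Schwartz functions proves the first claim.

By \eqref{e:mult} and tightness, every joint limit law of $(N/t^2,\Delta/\sqrt t)$ is infinitely divisible. Its first marginal has no Gaussian part, and its second has no jumps. By the L\'evy-Khintchine formula, the two components are independent.
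\end{proof}

\section{Fixed size and Gromov-weak convergence}
\label{S:fixed}
In this section we sharpen the weak limit \eqref{e:stable} to a local one. This yields the enumeration and the limit of all sampled distances. Vectors $\xi$ and $\xi_i$ below are arbitrary if (G) holds, and are $0$ otherwise.

\begin{lemma}[decay of characteristic functions]\label{L:decay}
Let $t_n\to\infty$ and $\theta_n\in[-\pi,\pi]$ with $t_n^2|\theta_n|\to\infty$. Put $F_n:=\exp(\ii\theta_nN+\ii\xi\cdot\Delta/\sqrt{t_n})$. Then $M^{F_n}_{t_n}\to0$.
\end{lemma}

\begin{proof}
We may assume that $\theta_n$ has constant sign and converges to some $\theta$.

\emph{Case $\theta=0$. } Fix $a>0$ and put $s_n:=(a/|\theta_n|)^{1/2}$. Then $s_n\to\infty$ and $s_n=o(t_n)$. By \eqref{e:factor}, \eqref{e:stable} and, if $\xi\neq0$, Proposition~\ref{P:clt}, the measures $M^{F_n}_{s_n}$ converge to $w\,u\otimes u$ with $|w|=e^{-\sigma\sqrt a}$. Apply \eqref{e:product} to $s_n$ and $t_n-s_n$. It shows that every limit point of $M^{F_n}_{t_n}$ has total variation at most $Ce^{-\sigma\sqrt a}$. Now let $a\to\infty$.

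\emph{Case $\theta\ne0$. } It suffices to show $Q_{t_n}[F_n;\mathcal P]\to0$ for every event $\mathcal P$ that prescribes the first $J$ ribs of both ends. Choose $a$ such that the prescribed ribs lie within distance $a$ of the respective endpoint.

Give the sites of $\Z^d$ independent uniform marks, and let $Y$ be the set of sites whose mark exceeds those of all their neighbors. No two sites of $Y$ are neighbors. Fix $Y$. For a chain $(A,0,y)$ let $Y'$ be the set of sites of $Y$ at distance more than $a+L$ from $0$ and $y$. Let $A'$ be $A$ with all its leaves in $Y'$ removed.

The polymer $A'$ has no leaves in $Y'$. The chains that reduce to $(A',0,y)$ are obtained as follows: each site $v\in Y'\setminus V(A')$ with $j_v\ge1$ neighbors in $A'$ is either left empty or attached by one of $j_v$ bonds. These choices do not constrain each other. They do not affect the length, $\Delta$ or $\mathcal P$. So, given $(A',0,y)$, the conditional mean of $e^{\ii\theta_nN}$ has modulus
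\[
 \prod\nolimits_v\frac{|1+j_vze^{\ii\theta_n}|}{1+j_vz}\le(1-c)^{\#(Y'\cap\partial A)},
\]
for large $n$ and each such $A$. Here $\partial A$ is the outer vertex boundary of $V(A)$, and $c>0$ depends on $\theta$.

As $d\ge2$, the isoperimetric inequality gives $\#\partial A\to\infty$ in $Q_{t_n}$-measure. The set $Y$ is stationary, finitely dependent and independent of the chain, and it has positive density. Hence $\#(Y'\cap\partial A)\to\infty$ in measure, and averaging over $Y$ finishes the proof.
\end{proof}

Put $q_t(n):=Q_t(N=n)$.

\begin{proposition}[anti-concentration]\label{P:anti}
For all $t>0$ and $n\ge1$,
\begin{equation}\label{e:anti}
 \|q_t\|_2^2\le Ct^{-2},\qquad \max_{j\le n}q_t(j)\le Ct^{-2}e^{-ct/\sqrt n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\hat q_t(\theta):=Q_t[e^{\ii\theta N}]$. By Lemma~\ref{L:decay} there are $a$ and $t_0$ such that $|\hat q_t(\theta)|\le\frac14$ for $t\ge t_0$ and $at^{-2}\le|\theta|\le\pi$. Cutting gives $0\le q_{2t}\le q_t*q_t$ pointwise. By Parseval's identity, for $t\ge t_0$,
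\[
 \|q_{2t}\|_2^2\le\frac1{2\pi}\int_{-\pi}^\pi|\hat q_t(\theta)|^4\,\dd\theta\le Cat^{-2}+\tfrac1{16}\|q_t\|_2^2 .
\]
Thus $x(t):=t^2\|q_t\|_2^2$ satisfies $x(2t)\le4Ca+x(t)/4$. It is bounded on $(0,2t_0]$, and hence everywhere. For $j\le n$ we have $q_{4t}(j)\le Q_{2t}(N\le n)\,\|q_{2t}\|_\infty$ and $\|q_{2t}\|_\infty\le\|q_t\|_2^2$. The second bound now follows from \eqref{e:small}.
\end{proof}

Fix a shape with $k\ge3$ leaves and numbers $s_1,\dots,s_{2k-3}>0$ with sum $S$. Consider the assembly with a node at each inner vertex, and a chain from $Q_{t_i}$, $t_i:=s_i\sqrt n/\sigma$, on the $i$-th edge. Call its free endpoints $x_1,\dots,x_k$. Its \emph{size} is the total number of bonds in pieces and links, namely $\sum_iN_i+k-3$ plus the sizes of the nodes.

Suppose that an event $\mathcal E$ does not depend on one of the $k$ chains that end at a leaf. Integrating over this chain first, Proposition~\ref{P:anti} gives
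\begin{equation}\label{e:spare}
 \operatorname{mass}(\mathcal E,\ \text{size}=n)\le\frac Cn\operatorname{mass}(\mathcal E),
\end{equation}
with $C$ depending on the $s_i$. Since $k\ge3$, this applies to every event that concerns only two pieces and their relative position.

\begin{proposition}[local limit theorem]\label{P:llt}
Let $f=1$ or $f=\deg/2$. Let $I_n$ be the integral of $\prod_jf(x_j)\prod_ie^{\ii\xi_i\cdot\Delta_i/\sqrt{t_i}}$ over the disjoint assemblies of size $n$. Then
\[
 nI_n\to\Theta^{k-2}\,u[f]^k\,\frac{Se^{-S^2/2}}{\sqrt{2\pi}}\,\prod\nolimits_ie^{-D|\xi_i|^2/2}.
\]
\end{proposition}

\begin{proof}
We make three changes. We discard assemblies with a chain shorter than $2J$. We forbid only $J$-local intersections. And we restrict the nodes, and the first $J$ ribs of all ends, to finite sets. By \eqref{e:spare} and Lemma~\ref{L:local}, the resulting error in $nI_n$ has arbitrarily small limes superior if $J$ and the finite sets are large.

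After these changes, $I_n$ is a fixed finite linear combination of terms
\[
 \frac1{2\pi}\int_{-\pi}^\pi e^{-\ii\theta(n-n_0)}\prod\nolimits_iQ_{t_i}\bigl[e^{\ii\theta N+\ii\xi_i\cdot\Delta/\sqrt{t_i}};\,\mathcal P_i\bigr]\,\dd\theta ,
\]
where $n_0$ is a constant and $\mathcal P_i$ prescribes the first $J$ ribs of both ends.

There are at least three factors. On $\{|\theta|\ge a/n\}$ bound one of them by Lemma~\ref{L:decay}, and two others by the Cauchy-Schwarz inequality. The Fourier coefficients of the $i$-th factor are at most $q_{t_i}$ in modulus, so its squared $L^2$-norm is at most $C/n$. Hence the limes superior of $n$ times this part of the integral tends to $0$ as $a\to\infty$.

On the remaining range put $\theta=y/n$. By \eqref{e:factor} and Propositions~\ref{P:size} and~\ref{P:clt}, the $i$-th factor converges boundedly to
\[
 (u\otimes u)(\mathcal P_i)\;\E\bigl[e^{\ii yT_{s_i}}\bigr]\;e^{-D|\xi_i|^2/2}.
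\]
Here $T_s$ is the hitting time of $s$ by standard Brownian motion. The $T_{s_i}$ convolve to $T_S$, whose density at $1$ is $Se^{-S^2/2}/\sqrt{2\pi}$. Fourier inversion therefore produces this value. Finally, sum over the patterns, exhaust the finite sets and let $J\to\infty$. Each node then gives $\Theta$, and each free endpoint gives $u[f]$.
\end{proof}

\begin{theorem}[enumeration]\label{T:count}
Under the square condition, for lattice trees and for lattice animals,
\[
 a_n\sim C_*\,n^{-5/2}\lambda^n,\qquad\text{where}\quad C_*:=\frac{(U')^2}{b\,\sigma\sqrt{2\pi}}\in(0,\infty).
\]
\end{theorem}

\begin{proof}
Take $k=3$, $f=\deg/2$ and $\xi_i=0$. Since $\sum_v\deg(v)/2=|A|$, \eqref{e:tripod} gives
\[
 n^3a_nz^n=\frac{\sqrt n}{\sigma^3}\int_{\R_+^3}nI_n(s)\,\dd s .
\]
Applying \eqref{e:anti} to the chain with the largest parameter, we get $nI_n(s)\le C\|s\|_\infty^{-2}e^{-c\|s\|_\infty}$. This bound is integrable over $\R_+^3$. Since \eqref{e:aldous} is a probability density, the integral converges to $\Theta(U')^3/\sqrt{2\pi}$ by Proposition~\ref{P:llt}. It remains to insert $\Theta U'=\sigma^2/b$.
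\end{proof}

Define the rescaled metric and embedding by
\begin{equation}\label{e:scaling}
 r_n:=\frac{\sigma\,r}{\kappa_r\sqrt n},\qquad \phi_n(x):=\Bigl(\frac\sigma D\Bigr)^{1/2}\,\frac{x-\rho_n}{n^{1/4}} .
\end{equation}

\begin{cor}[Gromov-weak convergence]\label{C:Gw}
Let $x_1=\rho_n,x_2,\dots$ be independent samples from $\mu_n$, and fix $k$.
\begin{enumerate}
\item The matrix $(r_n(x_i,x_j))_{i,j\le k}$ converges in law to the corresponding matrix for the CRT. Under \textup{(G)}, this holds jointly with convergence of $(\phi_n(x_i))_{i\le k}$ to the values of $\phi$ at the samples.
\item In probability, the blobs on the path from $x_1$ to $x_2$ have at most $o(\sqrt n)$ vertices each. Under \textup{(G)}, their largest Euclidean diameter is $o(n^{1/4})$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume $k\ge3$. First let $\mu_n$ be the degree measure. Call the sample \emph{regular} if $(A_n,x_1,\dots,x_k)$ is a disjoint assembly for some shape, with non-empty chains. The shape and the pieces are then determined by the bridge tree. The weight $z^n$ is $b^{k-3}$ times the weight of the assembly under the measures $\nu_{m_i}$, because each of the $k-3$ inner chains has two links.

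Given a regular sample with chain lengths $m_i$, draw $t_i$ independently with densities $t\mapsto p_t(m_i)$, and put $s_i:=\sigma t_i/\sqrt n$. By Proposition~\ref{P:llt} and Theorem~\ref{T:count}, the sub-probability density of the shape and $(s_i)$ is
\[
 \frac{b^{k-3}(\sqrt n/\sigma)^{2k-3}}{n^ka_nz^n}\,I_n(s)+o(1)\;\longrightarrow\;\Bigl(\frac{b\,\Theta U'}{\sigma^2}\Bigr)^{k-2}Se^{-S^2/2}=Se^{-S^2/2},
\]
where $f=\deg/2$ and $\xi_i=0$. The limit is the probability density \eqref{e:aldous}. By Scheff\'e's lemma the convergence holds in $L^1$, and the sample is regular with probability tending to one.

We may therefore argue for fixed $(s_i)$. By \eqref{e:spare} and Proposition~\ref{P:length}, the nodes are tight, and the $i$-th chain has end-to-end distance $\kappa_rt_i+o(\sqrt n)$. Under (G), Proposition~\ref{P:llt} shows that the $\Delta_i/\sqrt{t_i}$ converge to independent Gaussians. This proves (1).

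For (2) we use \eqref{e:spare} again, together with
\[
 Q_t(\#B(R_i)>\eps t\text{ for some }i)\le Ct\,\nu_1(\#B>\eps t)\to0 .
\]
Under (G), Lemma~\ref{L:diagram}(1) and $d\ge9$ give, for $a\ge1$,
\begin{equation}\label{e:blobtail}
 W\bigl[\#\{v\in B:|v|>a\}\bigr]\le\sum\nolimits_{|v|>a}G(v)^2\le Ca^{-5}.
\end{equation}
By the Cauchy-Schwarz inequality and Lemma~\ref{L:diagram}(3), $\nu_1(\operatorname{diam}B>2a)\le Ca^{-5/2}$. For $a=\eps\sqrt t$ this is $o(1/t)$, as required.

For the uniform measure, reweight the sample by the bounded factor $\prod_j2/\deg(x_j)$, which replaces $f$ by $1$. If $\Psi$ is a bounded continuous function of the quantities in (1), evaluated at uniform samples, we obtain
\[
 \E\bigl[(\#V(A_n)/n)^k\,\Psi\bigr]\to(U/U')^k\,\E[\Psi(\text{CRT})].
\]
Take $\Psi=1$ and $k=4,5,6$. As $\#V(A_n)/n$ is bounded above and below, it follows that $\#V(A_n)/n\to U/U'$ in probability. This gives (1). Part (2) carries over because the two measures are comparable.
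\end{proof}

\section{The lower mass-bound property}
\label{S:mass}
This section closes the gap between Gromov-weak and Gromov-Hausdorff-weak convergence. We first bound the height of a rooted polymer, and then show that light parts of $A_n$ are short.

For a polymer rooted at $0$ put $H:=\max_x\ell^+(0,x)$. Theorem~\ref{T:count} gives
\begin{equation}\label{e:rooted}
 W(|A|=n)\le(n+1)\,a_nz^n\le Cn^{-3/2}.
\end{equation}
We will use the following observation twice. Suppose that $H>4h$, and follow the blobs $B_1,B_2,\dots$ from $0$ to a maximizing vertex. Let $j_0\le h+1$ be the first index with $\sum_{j\le j_0}\#B_j>h$. Then
\begin{equation}\label{e:dichotomy}
\parbox{0.85\textwidth}{either $\#B_{j_0}>h$, or for every $j\le j_0$ the rooted polymer beyond the bridge from $B_j$ to $B_{j+1}$ has $H>2h$.}
\end{equation}

\begin{lemma}[one-arm bound]\label{L:arm}
We have $W(H\ge h)\le C/h$ for $h\ge1$. Moreover, for every $\delta>0$,
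\[
 \limsup_{h\to\infty}h\,W\bigl(H>h,\ |A|\le\delta h^2\bigr)\le C\sqrt\delta .
\]
\end{lemma}

\begin{proof}
Put $\vartheta(h):=W(H>h)$, and consider the event $\{H>4h,\ |A|\le\delta h^2\}$ with $\delta h^2\ge1$. By cutting and Lemma~\ref{L:diagram}(3), the first alternative in \eqref{e:dichotomy} has mass at most
\[
 \sum\nolimits_{j\le h+1}Z_{j-1}\,W(\#B>h)=o(1/h).
\]
In the second alternative, use $1\le h^{-1}\sum_{j\le j_0}\#B_j$ and cut before and after the $j$-th rib. By \eqref{e:nu1} and \eqref{e:small}, the mass is at most
\[
 \frac1h\sum_{j\ge1}\nu_{j-1}(N\le\delta h^2)\;\nu_1[\#B]\;\vartheta(2h)\le C\sqrt\delta\,\vartheta(2h).
\]
Hence
\begin{equation}\label{e:armrec}
 W\bigl(H>4h,\ |A|\le\delta h^2\bigr)\le C\sqrt\delta\,\vartheta(2h)+o(1/h).
\end{equation}
Fix $\delta$ with $C\sqrt\delta\le\frac14$. By \eqref{e:rooted}, $W(|A|>\delta h^2)=O(1/h)$. So $4h\,\vartheta(4h)\le\frac12\cdot2h\,\vartheta(2h)+C$ for large $h$, which proves the first claim. The second follows by inserting the first in \eqref{e:armrec}.
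\end{proof}

Orient each bridge of $A_n$ toward the side with more bonds, breaking a tie by a fixed rule. No blob has two outgoing bridges, since that would require at least $n+1$ bonds. So all bridges point toward one \emph{central blob}.

The side of a bridge away from the central blob, rooted at its endpoint of the bridge, is called a \emph{fringe}. Any two fringes are nested or disjoint, and each has degree measure at most $\frac12$. The other side of the bridge has at least $(n-1)/2$ bonds. Hence cutting the bridge, \eqref{e:rooted} and Theorem~\ref{T:count} give, for every function $f\ge0$ of a rooted polymer,
\begin{equation}\label{e:fringe}
 \E\sum_{\text{fringes }A'}f(A')\le\frac{b\,W[f]\,Cn^{-3/2}}{a_nz^n}\le Cn\,W[f].
\end{equation}

\begin{lemma}[all blobs are small]\label{L:blobs}
In probability, the largest blob of $A_n$ has $o(\sqrt n)$ vertices. Under \textup{(G)}, the largest Euclidean diameter of a blob is $o(n^{1/4})$.
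\end{lemma}

\begin{proof}
Each non-central blob is the root blob of a fringe. For these, apply \eqref{e:fringe} with $W(\#B>h)=o(h^{-2})$ and with \eqref{e:blobtail}. Given $A_n$, the central blob lies between two samples from the degree measure with probability at least $\frac12$. So it is covered by Corollary~\ref{C:Gw}(2).
\end{proof}

\begin{proposition}[lower mass-bound]\label{P:lmb}
For every $\eps>0$, the random variables
\[
 \Bigl(\min_{x\in V(A_n)}\mu_n\bigl\{y:r(x,y)\le\eps\sqrt n\bigr\}\Bigr)^{-1},\qquad n\in\N,
\]
are tight.
\end{proposition}

\begin{proof}
By comparability, it suffices to treat the degree measure. Let $x_1,x_2,\dots$ be samples from it, and put $h:=\eps\sqrt n/10$. By Lemma~\ref{L:blobs} we may assume that all blobs have at most $h$ vertices. Call a fringe \emph{light} if it has at most $\delta n$ bonds, and \emph{heavy} otherwise.

\emph{Step 1: light fringes are short. } For a rooted polymer, let $f$ be $\#B$ times the number of bridges at $B$ beyond which lies a polymer with $H>2h$ and at most $\delta n$ bonds. By cutting and Lemma~\ref{L:arm}, for large $n$,
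\[
 W[f]\le\nu_1[\#B]\;W(H>2h,\ |A|\le\delta n)\le C\sqrt\delta/(\eps h).
\]
If some light fringe has $H>4h$, then by \eqref{e:dichotomy} the sum of $f$ over all fringes exceeds $h$. By \eqref{e:fringe} and Markov's inequality, this has probability at most $C\sqrt\delta\,\eps^{-3}$. We fix $\delta$ so that this is small.

\emph{Step 2: heavy fringes are sampled. } There are at most $1/\delta$ minimal heavy fringes. So, except with probability $\delta^{-1}(1-\delta)^k+2^{1-k}$, every heavy fringe contains one of $x_1,\dots,x_k$, and the central blob lies between two of these points. Fix a large $k$. Together with Step 1, every vertex is then within distance $4h$ of a vertex $v$ whose blob lies between $x_i$ and $x_j$ for some $i,j\le k$.

\emph{Step 3: further samples form a net. } The CRT is a compact geodesic space in which samples are dense. By Corollary~\ref{C:Gw}(1) and the Portmanteau theorem, we can choose $k'$ such that, for large $n$, the following has probability close to one. For all $i,j\le k$ and $s\in[0,r(x_i,x_j)]$, there is $y\in\{x_1,\dots,x_{k'}\}$ with
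\[
 r(x_i,y)<s+h,\qquad r(x_j,y)<r(x_i,x_j)-s+h .
\]
For $v$ as in Step 2 take $s:=r(x_i,v)\wedge r(x_i,x_j)$. Then $r(x_i,y)<r(x_i,v)+h$ and $r(x_j,y)<r(x_j,v)+h$. The blob of $v$ lies between $y$ and one of $x_i,x_j$, say $x_i$. Additivity across bridges gives $r(x_i,y)\ge r(x_i,v)+r(v,y)-2h$, so $r(v,y)\le3h$. Thus every vertex is within distance $7h$ of $\{x_1,\dots,x_{k'}\}$.

On this event, every ball of radius $10h$ contains the ball of radius $h$ around some $x_i$ with $i\le k'$. Finally, for every $j\ge2$,
\[
 (1-1/j)^j\;\P\bigl(\mu_n\{y:r(x_1,y)<h\}\le1/j\bigr)\le\P\bigl(r(x_1,x_i)\ge h\text{ for }2\le i\le j+1\bigr).
\]
By Corollary~\ref{C:Gw}(1), the limes superior in $n$ of the right side tends to $0$ as $j\to\infty$. A union bound over the $k'$ samples completes the proof.
\end{proof}

By \cite[Theorem~6.1]{ALW16}, Gromov-weak convergence together with a lower mass-bound implies Gromov-Hausdorff-weak convergence. We use the form for random spaces given in \cite[Section~6]{ANS24}. Suppose that random compact metric probability spaces converge in law Gromov-weakly to a limit with full support, and that for each radius the inverse of the smallest mass of a ball is tight. Then they converge in law for the Gromov-Hausdorff-Prohorov metric. Roots sampled from the measures can be included. Corollary~\ref{C:Gw} and Proposition~\ref{P:lmb} verify the two hypotheses, and we obtain the main result.

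\begin{theorem}[convergence to the CRT]\label{T:crt}
Assume the square condition. Let $A_n$ be a uniform lattice tree or a uniform lattice animal with $n$ bonds. Let $r$ be the graph distance or the effective resistance, and let $\mu_n$ be the uniform or the degree measure. Then
\[
 \Bigl(V(A_n),\ \frac{\sigma\,r}{\kappa_r\sqrt n},\ \rho_n,\ \mu_n\Bigr)\ \Longrightarrow\ (\T,r_\T,\rho,\mu)
\]
in the Gromov-Hausdorff-weak topology. In particular, the diameter of $A_n$ divided by $\sqrt n$ converges in law to a multiple of the diameter of the CRT.
\end{theorem}

\section{Application to the embedding and the random walk}
\label{S:space}
In this last section we assume (G). We show that the embedding is uniformly continuous in the intrinsic metric, and deduce the limits of the polymer as a subset of $\R^d$ and of the random walk on it.

\begin{lemma}[tail of the displacement]\label{L:tail}
For all $m\ge1$ and $a>0$, we have $\nu_m(|\Delta|>a\sqrt m)\le Ca^{-5}$.
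\end{lemma}

\begin{proof}
Put $f_t(a):=Q_t(|\Delta|>a\sqrt t)$ and $x(t):=\sup_aa^5f_t(a)$. By \eqref{e:blobtail} and cutting, $\nu_m(|\Delta|>a)\le Cm^6a^{-5}$. So $Q_t(|\Delta|>a)\le Ca^{-5}$ for bounded $t$, and $x$ is locally bounded on $[1,\infty)$.

Let $t\ge1$, and split a chain from $Q_{kt}$ into $k$ parts with parameter $t$. Suppose that $|\Delta|>a\sqrt{kt}$, where $a\ge4L\sqrt k$. Then one part has displacement larger than $a\sqrt{kt}/2$, or two parts have displacement larger than $a\sqrt{kt}/(4k)$. Cutting only around these parts gives
\[
 f_{kt}(a)\le Ck\,f_t\bigl(a\sqrt k/2\bigr)+Ck^2f_t\bigl(a/(4\sqrt k)\bigr)^2,
\]
with $C$ independent of $k$. Therefore
\[
 a^5f_{kt}(a)\le\Bigl(32\,Ck^{-3/2}+4^5Ck^{9/2}f_t\bigl(a/(4\sqrt k)\bigr)\Bigr)\,x(t).
\]
Fix $k$ so that the first term in the bracket is at most $\frac14$. By the tightness in Proposition~\ref{P:clt}, there is $a_0$ such that the second is at most $\frac14$ for all $a\ge a_0$ and $t\ge1$. So $x(kt)\le\max\{Ca_0^5,\,x(t)/2\}$, and $x$ is bounded on $[1,\infty)$.

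To return to fixed length, let $a\ge3L$, cut after $j$ ribs, and average over $j\le m$. Since $\int_0^{2m}p_t(j)\,\dd t\ge c$ for $j\le m$,
\[
 \nu_m(|\Delta|>a)\le\frac Cm\sum_{j\le m}\nu_j\bigl(|\Delta|>\tfrac a3\bigr)\le\frac Cm\int_0^{2m}Q_t\bigl(|\Delta|>\tfrac a3\bigr)\,\dd t\le C\,m^{5/2}a^{-5}.
\]
For $a<3L$ this bound is trivial.
\end{proof}

\begin{proposition}[uniform continuity]\label{P:cont}
For every $\eps>0$,
\[
 \lim_{\delta\to0}\limsup_{n\to\infty}\P\Bigl(\max_{\ell(x,y)\le\delta\sqrt n}|x-y|>\eps n^{1/4}\Bigr)=0 .
\]
\end{proposition}

\begin{proof}
The \emph{depth} of a fringe is the number of bridges between its root and the central blob. A \emph{segment of scale $l$ at depth $i$} is a pair of fringes $A'\supseteq A''$ of depths $i$ and $i+l$ such that $A''$ contains a fringe of depth $i+2l-1$. Then $A'$ consists of a chain of length $l$, a bridge and $A''$, and $H(A'')\ge l$. Call the segment \emph{bad} if this chain has
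\[
 |\Delta|>w_l:=n^{1/4}(l/\sqrt n)^{1/20}.
\]
By \eqref{e:fringe} and Lemmas~\ref{L:arm} and~\ref{L:tail}, the expected number of bad segments of scale $l$ is at most $C(n/l)(\sqrt l/w_l)^5$.

Let $l_0$ be the largest power of two not exceeding $\delta\sqrt n$. Let $O$ be uniform on $\{1,\dots,l_0\}$ and independent of $A_n$. Call a segment \emph{selected} if its scale is a power of two $l\le l_0$ and its depth is congruent to $O$ modulo $l$. The probability that some selected segment is bad is at most
\[
 C\sum\nolimits_l\frac n{l^2}\Bigl(\frac{\sqrt l}{w_l}\Bigr)^5=C\sum\nolimits_l\Bigl(\frac l{\sqrt n}\Bigr)^{1/4}\le C\delta^{1/4}.
\]

Suppose that no selected segment is bad. Consider two nested fringes of depths $i<j\le i+\delta\sqrt n$. Move from depth $i$ to depth $j$ by the following rule. At depth $i'<j$, advance by the largest power of two $l\le l_0$ with $i'\equiv O$ modulo $l$ and $i'+2l-1\le j$. The value $l=1$ is always allowed, and each step is a selected segment.

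Each scale $l$ is used at most five times. Indeed, it is used at most four times with $j-i'<4l$. If it is used with $j-i'\ge4l$, then $2l\le l_0$, and the depth is congruent to $O$ modulo $2l$ after that step. It remains so, and all steps are multiples of $2l$, as long as $j-i'\ge4l$.

So the roots of the two fringes are at Euclidean distance at most
\[
 5\sum\nolimits_l(w_l+L)\le C\delta^{1/20}n^{1/4}+C\log n .
\]
A path in the bridge tree splits, at its blob of least depth, into at most two such monotone parts. Lemma~\ref{L:blobs} controls that blob and the blobs at both ends, and the claim follows.
\end{proof}

Consider compact rooted metric probability spaces with a continuous map to $\R^d$. Two of them are $\eps$-close if there is a correspondence that contains the pair of roots, has distortion at most $\eps$, has mass at least $1-\eps$ under some coupling of the measures, and on which the two maps differ by at most $\eps$. This defines the \emph{spatial Gromov-Hausdorff-weak topology}; compare \cite[Section~7]{Cro18}.

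\begin{theorem}[spatial scaling limit]\label{T:space}
Assume \textup{(G)}, and recall \eqref{e:scaling}. For lattice trees and for lattice animals,
\[
 \bigl(V(A_n),r_n,\rho_n,\mu_n,\phi_n\bigr)\ \Longrightarrow\ (\T,r_\T,\rho,\mu,\phi)
\]
in the spatial Gromov-Hausdorff-weak topology. In particular, $(\phi_n)_*\mu_n$ converges in law to ISE, jointly with convergence of $\phi_n(V(A_n))$ to its support in the Hausdorff metric.
\end{theorem}

\begin{proof}
Let $X_{n,k}$ be the space formed by the samples $x_1=\rho_n,x_2,\dots,x_k$, with their empirical measure and the restrictions of $r_n$ and $\phi_n$. For fixed $k$ it converges in law to its analogue for the CRT, by Corollary~\ref{C:Gw}. As $k\to\infty$, that analogue converges almost surely to the limit space.

By Proposition~\ref{P:lmb}, the number of $r_n$-balls of a given radius needed to cover $V(A_n)$ is tight, and so are the inverses of their masses. Hence, as $k\to\infty$, the Hausdorff distance between the sample and $V(A_n)$, and the Prohorov distance between the empirical measure and $\mu_n$, tend to $0$ in probability uniformly in $n$. By Proposition~\ref{P:cont} and $\ell\le r$, points that are close in $r_n$ have close images under $\phi_n$. So $X_{n,k}$ approximates the full space in probability as $n\to\infty$ and then $k\to\infty$. This proves the theorem.
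\end{proof}

Croydon \cite[Theorem~7.2]{Cro18} extended the invariance principle of \cite{ALW17} to resistance metrics. We need the following case. If random compact resistance metric spaces, with measures of full support, converge in law in the spatial topology, then the annealed laws of the embedded associated processes, started at the roots, converge in Skorokhod space.

For the effective resistance $r_n$ and the degree measure, the associated process is simple random walk sped up by $2\kappa_rn^{3/2}/\sigma$. For the CRT it is Brownian motion $(X_t)$ on $\T$, whose image under $\phi$ was studied in \cite{Cro09}. Theorem~\ref{T:space} therefore gives the following.

\begin{cor}[random walk]\label{C:walk}
Assume \textup{(G)}, and let $r$ be the effective resistance. Let $X^n$ be simple random walk on $A_n$ with unit jump rate, started from its stationary distribution. Then, under the annealed law,
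\[
 \bigl(\phi_n\bigl(X^n_{2\kappa_rn^{3/2}t/\sigma}\bigr)\bigr)_{t\ge0}\ \Longrightarrow\ \bigl(\phi(X_t)\bigr)_{t\ge0}
\]
in Skorokhod space, where $\rho_n:=X^n_0$ and $X_0=\rho$.
\end{cor}

\begin{remark}[scope]
The results are unconditional in the cases of Example~\ref{Ex:known}. We do not verify \textup{(S)} or \textup{(G)} in any new case. For the nearest-neighbor model in the remaining dimensions above eight, Theorems~\ref{T:count} and~\ref{T:crt} reduce \eqref{e:conj} and the convergence to the CRT to the finiteness of $G^{*4}(0)$.
\hfill$\qed$
\end{remark}

\end{document}
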